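\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}^{1}}
\newcommand{\M}{\overline{M}}
\renewcommand{\H}{\overline{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wbar}{\overline{\mathcal{W}}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Evee}{\mathbb{E}^{\vee}}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Vol}{Vol}
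\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\dev}{dev}

\title[Hurwitz-Hodge integrals and cone-manifolds]{Hurwitz-Hodge integrals,
spherical cone-manifolds, and Chern-Simons invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $SO(d)$. We compute the Hurwitz-Hodge
integrals which make up the small $J$-function of the orbifold $[\C^{d}/G]$.
Their generating functions are Chern-Simons invariants of flat bundles on the
regular part of the real orbifold $S^{d-1}/G$, and one of them is the volume of
$S^{d-1}/G$ as a function of its cone angles. As an application, we show that
the small quantum product of $[\C^{4}/G]$ is algebraic in exponential
coordinates. For dihedral groups it is given by the $A$-polynomial of a
two-bridge knot.
\end{abstract}

\maketitle

\section{Introduction}

Since Mumford's paper \cite{Mumford}, integrals of Chern classes of the Hodge
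bundle have been among the basic numbers in the enumerative geometry of curves.
Taken over families of branched covers, they are known as Hurwitz-Hodge
integrals, and they give the Gromov-Witten invariants of quotient singularities.
Any one of them can be found by a Riemann-Roch algorithm \cite{Tseng,Zhou}. The
problem is to recognize their generating functions. Bryan and Gholampour
\cite{BG} did this for two subgroups of $SO(3)$ and found trigonometric sums over
root systems, as the Crepant Resolution Conjecture predicts.

Here we treat all finite subgroups of $SO(d)$, for every $d$. In general there is
no crepant resolution to predict the answer. We find it instead in the geometry
of the real quotient $S^{d-1}/G$.

Let $V$ be an oriented Euclidean space of dimension at least two, let $S(V)$ be
its unit sphere, and let $G\subset SO(V)$ be finite. An element $h\in G$ turns
$\age(h)=\frac12\codim V^{h}$ orthogonal planes through angles $2\pi a_{j}$, with
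$0<a_{j}<1$. We put
\[
\delta(h)=\prod_{j}2\sin \pi a_{j}.
\]
We reserve the word \emph{rotation} for the elements of age one, and we take a
variable $x_{s}$ for each conjugacy class of rotations.

Consider the $G$-covers of $\P$ whose monodromy is a rotation at $n$ points and
is $h^{-1}$ at one further point. We integrate the top Chern class of the
$V$-part of the dual Hodge bundle, times a power of the cotangent class at the
last point. Summing over $n$ gives a power series $J_{h}(x)$, defined in
\S\ref{sec: notation}, with $J_{1}=1$ and $J_{s}=x_{s}$ for a rotation $s$. For a
representation $\rho$ of $G$ we set
\[
Z_{\rho}(x)=\frac{1}{|G|}\sum_{h\in G}
\frac{\delta(h)\,\chi_{\rho}(h)}{(2\pi)^{\age(h)}}\,J_{h}(x).
\]
Knowing all the $Z_{\rho}$ is the same as knowing all the integrals. When
$\dim V=3$, the series $2\pi Z_{\rho}$ are the affine linear forms which occur in
the root system formula of \cite{BG}. From dimension four on they are highly
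nonlinear.

For a plane $P\subset V$, let $G_{P}$ be the cyclic group which fixes $P^{\perp}$
pointwise. The orbifold $S(V)/G$ has cone angle $2\pi/|G_{P}|$ along the image of
$P^{\perp}$. We deform this angle to
\[
\alpha_{P}(x)=\frac{1}{|G_{P}|}\Big(2\pi+\sum_{1\neq s\in G_{P}}\delta(s)x_{s}\Big).
\]
For the trivial representation our result is the following.

\begin{theorem}\label{thm: volume}
For small real $x$, the edge lengths of a geodesic triangulation of $S(V)/G$ can
be deformed, analytically in $x$, to give a spherical cone-manifold $\Sigma_{x}$
with cone angles $\alpha_{P}(x)$. For any such deformation,
\[
Z_{\mathrm{triv}}(x)=\frac{\Vol(\Sigma_{x})}{\Vol(S(V))}.
\]
\end{theorem}

For instance, if $G$ is the even subgroup of a finite Coxeter group, then
$\Sigma_{x}$ is the double of a spherical simplex. In that case the Hurwitz-Hodge
integrals give the Taylor expansion of Schl\"afli's volume function at the
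Coxeter chamber.

Our main result, Theorem~\ref{thm: CS} below, identifies every $Z_{\rho}$ with a
Chern-Simons invariant, and so determines every $J_{h}$. When $\dim V=4$ the
singular set of $S^{3}/G$ is a knot, link or graph, and the result becomes very
explicit. Here is an example.

\begin{corollary}\label{cor: figure eight}
Let $\overline{\mathcal H}_{g}$ be the $g$ dimensional space of admissible degree
five covers of $\P$ with dihedral monodromy which are totally ramified over one
point and have ramification $(2,2,1)$ over $g+2$ further ordered points. Then
\begin{align*}
\sum_{g\geq0}\frac{x^{g}}{g!}\int_{\overline{\mathcal H}_{g}}\lambda_{g}
&=\frac{1+4\cos x}{\sqrt{5(2\cos x-1)(2\cos x+3)}}\\
&=1+\frac25\,\frac{x^{2}}{2!}+\frac{22}{5}\,\frac{x^{4}}{4!}+\dotsb .
\end{align*}
\end{corollary}

The relevant knot is the figure-eight, with cone angle $\pi+x$. The singularity
at $x=-\pi/3$ is the angle at which its geometry passes from spherical to
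hyperbolic \cite{MR,Porti}.

Earlier closed formulas concern abelian groups \cite{CCIT}, symmetric products of
the plane \cite{BryanGraber}, and subgroups of $SU(2)$ and $SO(3)$
\cite{BG,Hu,BriniMa}. They rest on toric mirror symmetry, on the WDVV equations,
or on comparison with a resolution. We know of no earlier link between these
integrals and cone-manifolds. Our proof combines several existing ideas:
Givental's spaces of polynomial maps \cite{Givental}, Bismut's Chern character on
loop space \cite{Bismut,GJP}, its flatness for Getzler's Gauss-Manin connection
\cite{Getzler}, and Etingof's Hecke algebras of orbifolds \cite{Etingof,ER}. The
cancellation of boundary terms by a local relation among loops is in the spirit
of \cite{ES}.

Our results are non-equivariant. The three dimensional potentials computed in
\cite{BG} appear only at the next order in the equivariant parameter, and we do
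not reprove them.

\section{Notation and Results}\label{sec: notation}

Let $\M(g_{1},\dotsc,g_{k})\subset\M_{0,k}(BG)$ be the stack of admissible
$G$-covers $\widetilde C$ of a $k$-pointed genus zero curve with monodromy in the
given conjugacy classes \cite{ACV}. Its degree over $\M_{0,k}$ is $1/|G|$ times
the number of tuples in these classes with product $1$. Let $\Evee$ be the bundle
with fiber $(H^{1}(\widetilde C,\mathcal O)\otimes V)^{G}$, and let $\psi$ be the
cotangent class of the last point, pulled back from $\M_{0,k}$. For
$\age(h)\geq2$ we define
\[
J_{h}(x)=|C_{G}(h)|\sum_{n\geq2}\ \sum_{(s_{1}),\dotsc,(s_{n})}
\frac{x_{s_{1}}\dotsb x_{s_{n}}}{n!}
\int_{\M(s_{1},\dotsc,s_{n},h^{-1})}c(\Evee)\,\psi^{\age(h)-2},
\]
where the $(s_{i})$ run over the conjugacy classes of rotations. Adding a trivial
line to $V$ does not change these integrals. So, except in
\S\ref{sec: deforming}, we assume that $\dim V=2m$.

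Let $\hat G\subset\Spin(V)$ be the preimage of $G$. Let $S^{+}\oplus S^{-}$ be the
spin representation and let $\gamma(v)$ be Clifford multiplication, with
$\gamma(v)^{2}=|v|^{2}$. If $P$ is an oriented plane with positive orthonormal
basis $e_{1},e_{2}$, then
\[
R_{P}(a)=\cos\pi a+\sin\pi a\;\gamma(e_{2})\gamma(e_{1})
\]
lifts the rotation of $P$ through $2\pi a$. When $P$ is understood, we write
\[
r=|G_{P}|,\qquad \hat s=R_{P}(1/r),\qquad e=e_{1}-ie_{2},
\]
and $s$ for the image of $\hat s$, which generates $G_{P}$. Note that
$\hat s^{\,r}=-1$.

We describe flat bundles by transition matrices. Fix the barycentric subdivision
of a $G$-invariant complete fan in $V$. Its cones of codimension zero and one are
called \emph{chambers} and \emph{walls}. Each $V^{g}$ is a union of cones, and
each closed chamber embeds in $V/G$.

Let $K$ be a Lie group and let $\sigma:\hat G\to K$ be a homomorphism with
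$\sigma(-1)$ central. A \emph{connection} assigns to adjacent chambers a
$K$-valued power series $U(C,C')$ with constant term $1$, such that
\[
U(C',C)=U(C,C')^{-1},\qquad U(gC,gC')=\sigma(\hat g)U(C,C')\sigma(\hat g)^{-1}.
\]
Given a cone of codimension two with oriented normal plane $P$, let
$C_{0},\dotsc,C_{l}=sC_{0}$ be the chambers met in turning around it through the
angle $2\pi/r$. The \emph{monodromy} at this cone is
\[
T=U(C_{0},C_{1})\dotsb U(C_{l-1},C_{l})\,\sigma(\hat s).
\]

Now let $\rho$ be a representation of $G$ and put
$\sigma^{\pm}=\rho\otimes S^{\pm}$. We will see that there are connections
$U^{\pm}$ all of whose monodromies are conjugate to
\begin{equation}\label{eqn: monodromy}
\sigma^{\pm}(\hat s)\exp\Big(\frac1r\sum_{k=1}^{r-1}x_{s^{k}}\,
\sigma^{\pm}(\hat s)^{k}\Big).
\end{equation}
They define equivariant flat bundles on the locus where $G$ acts freely, with
holonomy $\exp(\sum x_{s^{k}}\hat s^{\,k})$ once around $P^{\perp}$.

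A \emph{Clifford map} is an equivariant collection of linear maps
$\varphi_{C}:V\to\operatorname{Hom}(\sigma^{+},\sigma^{-})[[x]]$, one for each
chamber, with constant term $1\otimes\gamma$, such that
\[
\varphi_{C}(v)\,U^{+}(C,C')=U^{-}(C,C')\,\varphi_{C'}(v)
\qquad\text{for $v\in C\cap C'$.}
\]
Writing $\varphi=\varphi_{C}$ on $C$, we define the Chern-Simons invariant of the
pair of flat bundles by
\[
\CS(\varphi)=\frac1{|G|}\,
\frac{\int_{S(V)}\tr(\varphi^{-1}d\varphi)^{2m-1}}
{\int_{S(V)}\tr(\gamma^{-1}d\gamma)^{2m-1}},
\]
where in the denominator $\gamma(v)$ is the map $S^{+}\to S^{-}$.

\begin{theorem}\label{thm: CS}
For every finite $G\subset SO(V)$ and every $\rho$, there exist connections with
monodromy \eqref{eqn: monodromy} and a Clifford map $\varphi$ between them. For
any such choice,
\[
Z_{\rho}(x)=\CS(\varphi).
\]
\end{theorem}

The eigenvalues of \eqref{eqn: monodromy} are of the form $\eta e^{y_{\eta}}$,
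where
\begin{equation}\label{eqn: y}
\eta^{r}=-1,\qquad y_{\eta}=\frac1r\sum_{k=1}^{r-1}x_{s^{k}}\eta^{k}.
\end{equation}
In dimension four the theorem has the following consequences.

\begin{prop}\label{prop: algebraic}
If $\dim V=4$, the second derivatives of the $J_{h}$ are algebraic functions of
the $e^{y_{\eta}}$.
\end{prop}

Let $p\geq 3$ be odd, let $q$ be prime to $p$, and put $\zeta=e^{2\pi i/p}$. Let
$G$ be the dihedral group acting on $\R^{4}=\C^{2}$ which is generated by
$h=\operatorname{diag}(\zeta,\zeta^{q})$ and complex conjugation $s$. Then
$S^{3}/G$ is the 3-sphere, with cone angle $\pi$ along the two-bridge knot
$K(p,q)$. For $j\in\Z/p$ let $\sigma_{j}$ be the two dimensional representation of
$\hat G$ in which $-1$ acts by $-1$ and the lift of $h$ of order $p$ has
eigenvalues $\zeta^{\pm j}$. It deforms to an $SL_{2}$ representation of the knot
group in which the meridian has the eigenvalue $ie^{ix/2}$. Let $e^{il_{j}(x)}$ be
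the corresponding eigenvalue of the longitude. These pairs of eigenvalues lie on
the curve defined by the $A$-polynomial \cite{CCGLS}.

\begin{prop}\label{prop: two bridge}
For $k\not\equiv0 \bmod p$,
\[
\sum_{n\geq2}\frac{x^{n-2}}{(n-2)!}\int_{\M(s,\dotsc,s,h^{-k})}c_{n-2}(\Evee)
=\pm\frac1p\sum_{j\in\Z/p}\zeta^{jk}\,l_{j}'(x),
\]
where $s$ is repeated $n$ times, and the sign makes the constant term $1$.
\end{prop}

\subsection{Outline of the proof}
In \S\ref{sec: deforming} we construct the flat bundles and deduce
Theorem~\ref{thm: volume} from Theorem~\ref{thm: CS}. In \S\ref{sec: flattening}
we rewrite $J$ on a compactification of the Hurwitz space which needs no virtual
class. This costs a change of variables $c=c(x)$.

In \S\ref{sec: loops} we study algebraic loops in the real orbifold $V/G$. They
form one manifold for each number of branch points in the unit disc. These
manifolds meet, $r+1$ at a time, along the loops which cross a fixed space
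$P^{\perp}$. In \S\ref{sec: computing Z} we weight each branch point by $c_{s}$
and each loop by a Chern character. The boundary terms cancel if the monodromy
satisfies
\begin{equation}\label{eqn: Hecke}
T^{r}+\sum_{k=1}^{r-1}c_{s^{k}}T^{k}+1=0.
\end{equation}
We then evaluate the resulting integral twice. Pushing the branch points to the
center of the disc gives $Z_{\rho}$, and shrinking the loops to constants gives
$\CS(\varphi)$. Dimension four is treated in \S\ref{sec: four}.

\section{Deforming flat bundles}\label{sec: deforming}

The next proposition is closely related to the flatness theorems for Hecke
algebras in \cite{Etingof,ER}. We consider two cases:
\begin{enumerate}
\item[(a)] $K=GL(\sigma)$, and $Y_{P}$ is a polynomial in $\sigma(\hat s)$;
\item[(b)] $K=\Spin(V)$, $\sigma$ is the inclusion, and
$Y_{P}\in\mathfrak{so}(P)$.
\end{enumerate}
In both, $Y_{P}$ is linear in $x$, is equivariant in $P$, vanishes when $r=1$, and
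changes sign with the orientation of $P$. The exponent in
\eqref{eqn: monodromy} has these properties, since reversing the orientation
replaces the lift $\hat s^{\,k}$ of $s^{k}$ by $\hat s^{\,k-r}=-\hat s^{\,k}$.

\begin{prop}\label{prop: existence}
There is a connection whose monodromies are conjugate to
$\sigma(\hat s)\exp Y_{P}$. It is unique up to gauge transformations
$U(C,C')\mapsto k_{C}U(C,C')k_{C'}^{-1}$, with $k$ equivariant and of constant
term $1$.
\end{prop}

\begin{proof}
Let $X$ be the cell complex dual to the fan. It is a ball, so its equivariant
cochains with values in the Lie algebra $\mathfrak k$ have no higher cohomology.

Suppose that the problem is solved below degree $l$, and extend the solution
arbitrarily to degree $l$. The normal space to the conjugacy class of
$\sigma(\hat s)$ is $\mathfrak k^{G_{P}}$, and $Y_{P}$ is central in this algebra.
So, up to degree $l$, the monodromy is conjugate to
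$\sigma(\hat s)\exp(Y_{P}+o/r)$, by an element with constant term $1$, for a
unique $o\in\mathfrak k^{G_{P}}$ of degree $l$. The elements $o$ form an
equivariant 2-cochain. Changing the extension by an equivariant 1-cochain changes
$o$ by its coboundary. Thus $H^{1}(X)=0$ gives uniqueness at each order, and
$H^{2}(X)=0$ gives existence once we know that $o$ is a cocycle.

By uniqueness, it suffices for this to solve the problem on the 3-cell dual to a
cone $\tau$ of codimension three, equivariantly for its stabilizer
$G_{\tau}\subset SO(3)$. Here we may replace $K$ by a subgroup $K_{\tau}$. In case
(a), decompose $\sigma$ into irreducible $\hat G_{\tau}$-modules and take the
product of their general linear groups. In case (b), take a circle containing
$\hat G_{\tau}$ if $G_{\tau}$ is cyclic, and $\Spin(\tau^{\perp})$ otherwise. In
each case $\mathfrak k_{\tau}^{G_{\tau}}$ injects into the abelianization of
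$\mathfrak k_{\tau}$.

The obstruction is the sum of $o$ over the faces of the 3-cell. It lies in
$\mathfrak k_{\tau}^{G_{\tau}}$, so we may compute it in the abelianization. There
the logarithms $rY_{P}+o$ of the holonomies around the faces add up to zero. The
terms $rY_{P}$ cancel in pairs, because each $P^{\perp}\supset\tau$ meets the
boundary of the cell in two faces with opposite orientations. Hence the
obstruction vanishes.
\end{proof}

We can now construct a Clifford map. Let $v$ span a ray of the fan. The map
$1\otimes\gamma(v)$ identifies $\sigma^{+}$ with $\sigma^{-}$ as
$\hat G_{v}$-modules. On the chambers containing $v$, the connections $U^{\pm}$
then solve the same problem for $G_{v}\subset SO(v^{\perp})$. By uniqueness,
$1\otimes\gamma(v)$ deforms to a $G_{v}$-equivariant family of intertwiners
$\varphi_{C}(v)$. We do this for one ray in each orbit, and extend by equivariance
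and linearity. This proves the first assertion of Theorem~\ref{thm: CS}.

\begin{proof}[Proof of Theorem~\ref{thm: volume}, assuming Theorem~\ref{thm: CS}]
A deformation $\Sigma_{x}$ amounts to a connection of type (b), with
\[
Y_{P}=\tfrac12\big(\alpha_{P}(x)-2\pi/r\big)\gamma(e_{2})\gamma(e_{1}),
\]
and equivariant linear maps $\dev_{C}:V\to V$ which deform the identity and
satisfy $\dev_{C}=U(C,C')\dev_{C'}$ on the walls. The connection exists by
Proposition~\ref{prop: existence}. Around a ray $v$ it is gauge equivalent to the
solution for $\Spin(v^{\perp})$, which fixes $v$. This gives the vectors
$\dev_{C}(v)$. By Artin's theorem \cite{Artin1}, a formal solution of these
analytic equations yields a convergent one.

Now take any such deformation. If $\dim V$ is odd we add a trivial line, which
suspends $\Sigma_{x}$ and preserves the ratio of volumes. Let $L$ be the
connection of type (a) on the trivial character with
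$Y_{P}=\frac1r\sum x_{s^{k}}\cos(\pi k/r)$. Since $\hat s^{\,k}=R_{P}(k/r)$, the
connections on $S^{\pm}\otimes L$ have monodromy \eqref{eqn: monodromy}, and
$\varphi=\gamma\circ\dev$ is a Clifford map. The form
$\tr(\gamma^{-1}d\gamma)^{2m-1}$ is invariant under $SO(V)$ and scaling. It is
therefore a multiple of the solid angle form, plus a multiple of $d\log|v|$ when
$m=1$. Hence $\CS(\varphi)=\Vol(\Sigma_{x})/\Vol(S(V))$.
\end{proof}

\section{Flattening the Hurwitz space}\label{sec: flattening}

Let $H_{n}$ be the stack of $G$-covers of $\P$ which are branched over distinct
ordered points $p_{1},\dotsc,p_{n}\in\C$, with rotations $s_{i}$ as monodromy, and
possibly over $\infty$. We write $w$ for the coordinate and $h$ for the monodromy
along a large positive circle.

Let $\V$ be the vector bundle on $\P$ whose sections are the equivariant
holomorphic maps from the cover to $V_{\C}$. These are the locally bounded
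holomorphic sections of the associated flat bundle. If $s_{i}$ turns $P$ through
$2\pi a$, then near $p_{i}$ the bundle $\V$ is generated by
\[
P^{\perp},\qquad(w-p_{i})^{a}e,\qquad(w-p_{i})^{1-a}\bar e.
\]
We embed $V_{\C}/G$ in a vector space by real homogeneous invariants, and write
$\Fbar$ for the single valued map induced by a section $F$.

Let $\H_{n}\supset H_{n}$ be the stack of degree one twisted stable maps to
$\P\times BG$ in which the $p_{i}$ remain in $\C$. It is smooth, and proper over
$\C^{n}$. A two dimensional torus acts with weight $z$ on $\C$ and weight $t$ on
$V_{\C}$. For a class function $\chi$ we define, by localization,
\begin{equation}\label{eqn: bold J}
\mathbf J(x;\chi)=\sum_{n\geq0}\frac1{n!}\int_{\H_{n}}x_{s_{1}}\dotsb x_{s_{n}}\,
\chi(h)\,\frac{t^{\dim V^{h}}}{\mathrm e(R\Gamma(\V))}.
\end{equation}
Here $\mathrm e$ is the equivariant Euler class, and cohomology is taken on the
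nodal twisted curve.

\begin{lem}\label{lem: J}
At $t=0$ we have
$\mathbf J(x;\chi)=\frac1{|G|}\sum_{h}\chi(h)z^{-\age(h)}J_{h}(x)$.
\end{lem}

\begin{proof}
The terms $n=0,1$ give $J_{1}$ and $J_{s}$. For $n\geq2$ the fixed locus consists
of covers of a bubble attached at $0$. As usual it contributes the integral over
$\M(s_{1},\dotsc,s_{n},h^{-1})$ with the factor $1/z(z-\psi)$. On a component with
monodromy group $\Gamma$, the last factor in \eqref{eqn: bold J} is
$t^{\dim V^{h}-\dim V^{\Gamma}}\mathrm e(\Evee)$, and $\Evee$ has rank
$n+\age(h)-\codim V^{\Gamma}$. At $t=0$ this factor is $c_{n-\age(h)}(\Evee)$;
both vanish unless $V^{\Gamma}=V^{h}$. The lemma follows by counting degrees.
\end{proof}

The push-forward of $\V$ to $\H_{n}\times\P$ is a vector bundle except where
branch points collide. We now repair this.

\begin{lem}\label{lem: flattening}
There is an equivariant proper normal modification $B_{n}\to\H_{n}$, trivial over
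$H_{n}$, such that $\V$ extends across the collisions to a vector bundle on
$B_{n}\times\P$. It has the following properties.
\begin{enumerate}
\item[(i)] Where no $p_{i}$ lies on a given circle and $k$ of them lie inside,
restricting the cover to the inside defines a holomorphic map to $B_{k}$,
compatible with $\V$.
\item[(ii)] For $b\in B_{n}$, local sections $F$ of $\V_{b}$ are bounded, and
$\Fbar(p_{i})$ lies in the branch locus of $V_{\C}\to V_{\C}/G$.
\end{enumerate}
\end{lem}

\begin{proof}
Locally on $\H_{n}$, choose a map $\V\to\mathcal O(l)^{2m}$ which is an
isomorphism at the generic point of each fiber. Over $H_{n}$ its cokernel gives a
map to a Quot scheme. Let $B_{n}$ be the normalized closure of the graph. The
universal subsheaf is the required extension.

On a normal base the collisions have codimension two in the product with $\P$. So
an extension of $\V$ is unique if it exists, and the map to
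$\mathcal O(l)^{2m}$ extends to it. Thus a dominant map from a normal space to
$\H_{n}$ lifts to $B_{n}$ exactly when $\V$ extends. This universal property
shows that the local constructions glue equivariantly, and it gives (i). For
(ii), extend $F$ to nearby $b$. Then $\Fbar$ is holomorphic outside codimension
two, hence everywhere, and the assertions follow by continuity from $H_{n}$.
\end{proof}

Let $\mathbf I(c;\chi)$ be defined by \eqref{eqn: bold J}, with $B_{n}$ and its
bundle in place of $\H_{n}$, and with new variables $c_{s}$ in place of $x_{s}$.

\begin{prop}\label{prop: mirror}
There is a change of variables $c_{s}=x_{s}+\dotsb$ such that
$\mathbf J(x;\chi)=\mathbf I(c;\chi)$. For $s\in G_{P}$, the series $c_{s}$
involves only the variables of $G_{P}$, and it is the same as for the group
$G_{P}\subset SO(P)$.
\end{prop}

\begin{proof}
Fix $n$ and the class of $h$, and take $N\gg n$. Let $\mathcal P_{n}\to\H_{n}$ be
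the space of sections of $\V(N\cdot\infty)$ on the twisted curve. It has a
virtual class of dimension
\[
\nu=2m(N+1)-\age(h),
\]
which is independent of $n$. Let $\mathcal P_{n}'\to B_{n}$ be the corresponding
space for the extended bundle. It is a vector bundle, whose total space also has
dimension $\nu$.

The equivariant integrals of $1$ over $\mathcal P_{n}$ and $\mathcal P'_{n}$ are
the integrals occurring in $\mathbf J$ and $\mathbf I$, up to a common nonzero
factor which depends only on $h$ and $N$. Both spaces map to a vector space by
$F\mapsto(p_{1},\dotsc,p_{n},\Fbar)$. These maps are proper, since they are
homogeneous and $\Fbar=0$ implies $F=0$. So it suffices to compare the image
cycles.

Consider a stratum of $\mathcal P_{n}$ on which the $p_{i}$ occupy $k$ distinct
points. Let $g_{j}$ be the monodromy around the $j$th point, and let
$\Gamma_{j}\ni g_{j}$ be the monodromy group of that cluster. A section is
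constant over the bubbles, so it is a section on the main component with value in
$V^{\Gamma_{j}}_{\C}$ at the $j$th point. By Riemann-Roch, the image of the
stratum has dimension
\[
\nu+\sum_{j=1}^{k}\big(1+\age(g_{j})-\codim V^{\Gamma_{j}}\big).
\]
Now $\codim V^{\Gamma_{j}}\geq\max(2,2\age(g_{j}))$. So the dimension is at most
$\nu$, with equality exactly when each $g_{j}$ is a rotation and $\Gamma_{j}$
lies in the group $G_{P_{j}}$ containing it. The image of the virtual class is
therefore a combination of components of the images of the $\mathcal P'_{k}$,
placed along diagonals of $\C^{n}$.

We claim that each multiplicity is a product of one factor for each cluster, and
that this factor depends only on $G_{P_{j}}\subset SO(P_{j})$ and on the
monodromies in the cluster. A general section singles out a reduction of the
cover to $G_{P_{j}}$ near the $j$th point. Near the fiber over a general point of
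the image, we may therefore replace $\H_{n}$ by a product $\prod U_{j}$, where
$U_{j}$ parametrizes twisted $G_{P_{j}}$-covers of a small disc. Let $\V'$ be the
vector bundle which agrees with $\V$ outside these discs and is generated on the
$j$th disc by
\[
P_{j}^{\perp},\qquad\prod(w-p_{i})^{a_{i}}e,\qquad\prod(w-p_{i})^{1-a_{i}}\bar e,
\]
the products being taken over the cluster. There is an exact triangle
\[
R\Gamma(\V'(N\cdot\infty))\to R\Gamma(\V(N\cdot\infty))\to
\textstyle\bigoplus_{j}\mathcal T_{j}.
\]
Here $\mathcal T_{j}$ is a perfect complex in degrees $0,1$ on $U_{j}$, to which
$P_{j}^{\perp}$ contributes nothing. The first term is a vector bundle. Hence
$\mathcal P_{n}$ is smooth over the product of the spaces of sections of the
$\mathcal T_{j}$, and its virtual class is the pull-back of the product of
theirs. This proves the claim.

Call the factors $\mu(s_{1},\dotsc,s_{l})$; for a single point $\mu(s)=1$. Summing
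over the partitions of $\{1,\dotsc,n\}$ into clusters proves the proposition, with
\[
c_{s}=\sum_{l\geq1}\frac1{l!}\sum_{\substack{1\neq s_{i}\in G_{P}\\
s_{1}\dotsb s_{l}=s}}\mu(s_{1},\dotsc,s_{l})\,x_{s_{1}}\dotsb x_{s_{l}}.\qedhere
\]
\end{proof}

\section{Loops in $V/G$}\label{sec: loops}

Fix $n_{0}$ and take $N$ large compared with $n_{0}$. In what follows
$n\leq n_{0}$, and $\D$ is the open unit disc. Let $\W_{n}$ be the space of pairs
$(b,F)$, where $b\in B_{n}$ has all its branch points in $\D$, and $F$ is a
holomorphic section of $\V_{b}(N\cdot0)$ over $\overline\D$ which takes values in
$V$ on the circle. After choosing a sheet, the boundary value of $F$ is a path
$F(\theta)\in V$ with $F(2\pi)=hF(0)$. We call it the \emph{loop}.

Reflection in the circle doubles $\V_{b}|_{\overline\D}$ to a real bundle of
degree $-2n$ on $\P$. Its global sections are flat by
Lemma~\ref{lem: flattening}(ii), so its line bundle summands have degrees between
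$-2n$ and $0$. The $F$ are its real sections with poles of order $N$ at $0$ and
$\infty$. Hence $\W_{n}$ is a real vector bundle over an open subset of $B_{n}$,
and
\[
\dim_{\R}\W_{n}=2m(2N+1)
\]
for every $n$. Moreover, jets of $F$ at points of the circle can be prescribed
freely, up to total length $2N-2n$.

\subsection{Orientations}
The fiber of $\W_{n}$ is the kernel of a surjective Cauchy-Riemann operator on the
disc with a totally real boundary condition. A lift $\hat h\in\hat G$ of $h$ gives
a spin structure on the boundary condition, and hence orients the index of the
operator \cite[\S8.1]{FOOO}. We use the following standard properties.
\begin{enumerate}
\item[(O1)] The orientation is continuous in families, and is reversed when
$\hat h$ is replaced by $-\hat h$.
\item[(O2)] It is compatible with direct sums of even rank and index. For the
trivial bundle and $\hat h=1$ it is the orientation of $V$.
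\item[(O3)] Modifying the bundle at an interior point changes the index by a
complex vector space with its complex orientation.
\end{enumerate}
Together with the complex orientation of $B_{n}$, the lift $\hat h$ thus orients
$\W_{n}$.

\begin{lem}\label{lem: sign}
Let $\V_{h}$ be the bundle on the disc generated by $V^{h}$ and by the sections
$w^{a_{j}}e$, $w^{1-a_{j}}\bar e$ of the planes $P_{j}$ which $h$ rotates. Its
index is $V^{h}$. The lift $\hat h=\prod R_{P_{j}}(a_{j})$ gives $V^{h}$ the
orientation for which $V=\bigoplus P_{j}\oplus V^{h}$, multiplied by
$(-1)^{\age(h)}$.
\end{lem}

\begin{proof}
By (O2) we may assume that $V$ is a plane. The doubled bundle is then
$\mathcal O(-1)^{2}$ for all $a\in[0,1]$, so the operator is invertible and we may
take $a=0$. The bundle now consists of the sections of the trivial bundle whose
$\bar e$ coordinate vanishes at $0$. This coordinate is an orientation reversing
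map $V\to\C$, so (O3) gives the sign $-1$.
\end{proof}

\subsection{The boundary}
We close up $\W_{n}$ by recording only the data on which our integrals will
depend. The map $\Fbar$ lies in a finite dimensional space $\mathcal L$ of Laurent
polynomials. The principal part $q(F)$ lies in $\Q_{n}=\V(N\cdot0)/\V$, a complex
bundle of rank $2mN$ on $B_{n}$. Cover $\overline\D^{n}$ by open sets on which no
$p_{i}$ lies on a fixed circle $|w|=R$, with $\frac12<R<1$, and a fixed number $k$
of them lie inside. Over such a set, let $\Wbar_{n}$ be the closure of the image
of
\[
\W_{n}\to\overline\D^{n}\times\Q_{k}\times\mathcal L,\qquad
(b,F)\mapsto(p,q(F),\Fbar).
\]
It is semi-algebraic. Over $H_{n}$ this map is injective on loops which are not
contained in $\bigcup_{g\neq1}V^{g}$, since $\Fbar$ then determines the cover. We
pass between these open sets, and to charts of the stacks, by partitions of unity.

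A \emph{simple crossing} is a point of $\W_{n}$ over $H_{n}$ whose loop meets
$\bigcup_{g\neq1}V^{g}$ exactly once, in the interior of a cone of codimension
two, with nonzero normal velocity.

\begin{lem}\label{lem: boundary}
The points of $\Wbar_{n}$ whose loop lies in a wall for an interval of time have
codimension at least three. Outside a set of codimension two, each point of
$\Wbar_{n}$ is one of the following:
\begin{enumerate}
\item a point over $H_{n}$ whose loop avoids $\bigcup_{g\neq1}V^{g}$;
\item a simple crossing;
\item a simple crossing of $\W_{n-1}$, with the remaining branch point on the
circle at the time of the crossing.
\end{enumerate}
\end{lem}

\begin{proof}
For points of $\W_{n}$ this follows from the freedom of jets, since
$B_{n}\setminus H_{n}$ has real codimension at least two.

Consider a limit in which $n'$ branch points stay in $\D$ and the others converge
to points $w_{j}$ of the circle. Since $B_{n'}$ is proper over $\C^{n'}$, we may
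assume that the inner covers converge. The sections converge away from the
$w_{j}$, and the limit is bounded there. By reflection and removal of
singularities it is a point $F$ of $\W_{n'}$.

Let $\Gamma_{j}$ be the monodromy group of the cluster at $w_{j}$ and its
reflection. The maps $\Fbar$ converge uniformly near $w_{j}$. So on a connected
component of the cover of a small disc around $w_{j}$, the sections stay close to
a single point of the orbit of $F(w_{j})$. It follows that
$F(w_{j})\in V^{\Gamma_{j}}$. This is at least three conditions unless
$\Gamma_{j}\subset G_{P}$ for some $P$. In that case, with $p^{*}=1/\bar p$, the
$e$ coordinates of the sections are divisible by
$\prod(w-p_{i})^{a_{i}}(w-p_{i}^{*})^{1-a_{i}}$. A cluster of $l$ points then
forces the $P$ component of $F$ to vanish to order $l$, which is $2l$ conditions.

Each $w_{j}$ contributes one parameter. So the limit points have codimension at
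least two unless there is a single cluster, consisting of a single point. This is
case (3). Finally, lying in a wall imposes at least $2N-2n$ conditions on $F$.
\end{proof}

\begin{lem}\label{lem: sheets}
Near a simple crossing of $P^{\perp}$ in $\W_{n}$, the hypersurface of simple
crossings is the common boundary of $r+1$ sheets, indexed by $k=0,\dotsc,r$. The
sheets $k=0,r$ are its two sides in $\W_{n}$. The sheet with $0<k<r$ is the part of
$\W_{n+1}$ where $p_{n+1}$ has monodromy $s^{k}$ and approaches the crossing.

On the $k$th sheet the loop turns through $-\pi+2\pi k/r$ as it passes
$P^{\perp}$. If this sheet is oriented by the lift $\hat s^{\,k}\hat h$, then all
the sheets induce the same orientation on their boundary.
\end{lem}

\begin{proof}
Let $a\in[0,1]$, and let $p\in\overline\D$ be near the crossing. Near $p$, replace
the doubled bundle by the one generated by
\[
P^{\perp},\qquad(w-p)^{a}(w-p^{*})^{1-a}e,\qquad(w-p)^{1-a}(w-p^{*})^{a}\bar e.
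\]
These sections are single valued off the segment $[p,p^{*}]$, and the construction
respects the real structure. The real sections with poles of order $N$ at $0$ and
$\infty$ form a vector bundle over the space of triples $(b,p,a)$. Let $\W^{a}$ be
its total space for fixed $a$.

When $|p|=1$ we get the sections of the original bundle with $F(p)\in P^{\perp}$.
So $\partial\W^{a}$ is the hypersurface of simple crossings, for every $a$. For
$a=k/r$ with $0<k<r$, the interior of $\W^{a}$ is the stated part of $\W_{n+1}$.
For $a=0$ or $1$ it is one side of the hypersurface, $p$ being the zero of the
$\bar e$ or $e$ coordinate of $F$. This identification preserves orientations by
(O3), because the equation for $p$ is holomorphic in $p$.

As $w$ passes $p$ along the circle, $\arg(w-p)$ increases by nearly $\pi$ and
$\arg(w-p^{*})$ decreases by nearly $\pi$. This gives the turning angle. The lifts
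$R_{P}(a)\hat h$ are continuous in $a$, so by (O1) the orientation induced on
$\partial\W^{a}$ does not depend on $a$.
\end{proof}

\section{Computing $Z_{\rho}$}\label{sec: computing Z}

The variables $c$ and $x$ are related as in Proposition~\ref{prop: mirror}. The
main step in the proof is the following.

\begin{prop}\label{prop: main}
Let $U^{\pm}$ be connections for $\rho\otimes S^{\pm}$ whose monodromies satisfy
\eqref{eqn: Hecke}, and let $\varphi$ be a Clifford map. Then
$\CS(\varphi)=Z_{\rho}(x)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm: CS}, assuming Proposition~\ref{prop: main}]
Write the roots of \eqref{eqn: Hecke} as $\eta e^{y_{\eta}}$, with $\eta^{r}=-1$
and $y_{\eta}(0)=0$. We must show that these $y_{\eta}$ are given by
\eqref{eqn: y}. By Proposition~\ref{prop: mirror} we may assume that $V=P$ and
$G=G_{P}$.

Let $\rho$ be a character, and put $\omega=\rho(s)$ and $\epsilon=e^{\pi i/r}$.
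Here connections satisfying \eqref{eqn: Hecke} and a Clifford map obviously exist.
The integral of $\varphi^{-1}d\varphi$ over $S^{1}/G$ is $\log T^{-}-\log T^{+}$.
So Proposition~\ref{prop: main} reads
\[
y_{\omega\epsilon}-y_{\omega/\epsilon}
=\frac1r\sum_{k=1}^{r-1}x_{s^{k}}\,\omega^{k}(\epsilon^{k}-\epsilon^{-k}).
\]
The product of the roots is constant, so $\sum y_{\eta}=0$. These equations imply
\eqref{eqn: y}. (We have recovered the type $A$ mirror map of \cite{CCIT}.)
\end{proof}

The rest of this section proves Proposition~\ref{prop: main}, modulo terms of
degree greater than $n_{0}$ in $c$.

\subsection{The integrand}
We work on $\W_{n}\times[0,1]$. At $u\in[0,1]$ we use the connections
$U^{\pm}(uc)$ and the map $\varphi(uc)$, whose coefficients are polynomials in
$u$.

Let $\xi$ be the vector field which generates the rotation
$(p,F(w))\mapsto(e^{i\phi}p,F(e^{-i\phi}w))$, and let $d_{\xi}=d-\iota_{\xi}$. If
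$A$ is a matrix valued function and $\theta$ is an angle, with $\xi A=0$ and
$\xi\theta=1$, we put
\[
[A]_{\theta}=A+d\theta\wedge dA.
\]
This operation is linear, and it satisfies
\begin{equation}\label{eqn: bracket}
d_{\xi}[A]_{\theta}=0,\qquad[AB]_{\theta}=[A]_{\theta}[B]_{\theta}.
\end{equation}
Our integrand is a product of three $d_{\xi}$-closed factors.

\emph{The branch points.} Let $\beta$ be a smooth function equal to $1$ near $0$
and to $0$ near $1$. We put
\[
\Omega=\prod_{i=1}^{n}c_{s_{i}}\big[u+(1-u)\beta(|p_{i}|)\big]_{\arg p_{i}}.
\]

\emph{The principal part.} We choose invariant Hermitian metrics on the $\Q_{n}$
which depend only on the cover over $|w|<\frac12$. To do so, take $n_{0}+1$
circles in this region, with disjoint annular neighborhoods. Let $\phi_{l}(|p|)\geq0$
vanish near the $l$th circle and equal $1$ outside its neighborhood. Fix invariant
metrics on the $\Q_{k}$, symmetric in the branch points. Pull them back by
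restriction to the inside of the $l$th circle, multiply by
$\prod_{i}\phi_{l}(|p_{i}|)$, and sum over $l$. At least one of these coefficients
is $1$, so we get a metric. (On the singular space $B_{n}$, smooth means smooth in
a local embedding.)

The metric and its Chern connection define an equivariant Thom form on $\Q_{n}$
with compact vertical support \cite[\S7.7]{BGV}. Let $\Theta$ be its pull-back by
$q(F)/\varepsilon$, where $\varepsilon>0$. Its components have degree at most
$4mN$.

\emph{The loop.} On $\sigma=\sigma^{+}\oplus\sigma^{-}$ put $U=U^{+}\oplus U^{-}$
and
\[
\Phi(v)=\begin{pmatrix}0&|v|^{2}\varphi(v)^{-1}\\ \varphi(v)&0\end{pmatrix}.
\]
Then $\Phi^{2}=|v|^{2}$. On each closed chamber the coefficients of $\Phi$ are
continuous, semi-algebraic, and homogeneous of degree one.

A general loop crosses finitely many walls transversally, at times which depend
smoothly on $F$. For even $k$ and $0<\theta_{1}<\dotsb<\theta_{k}<2\pi$, let
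$\Pi_{k}$ be the product, from left to right in order of time, of the factors
\[
[\Phi(F(\theta_{j}))]_{\theta_{j}}\quad(1\leq j\leq k)
\qquad\text{and}\qquad[U(C,C')]_{\theta},
\]
with one factor of the second kind for each time $\theta$ at which the loop passes
from $C$ to $C'$. Matrices are taken to commute with forms. Integrating over the
$\theta_{j}$, we define
\[
\ch_{k}=\int\str\big(\Pi_{k}\,\sigma(\hat h)\big).
\]
By equivariance and cyclicity of the trace, this does not depend on the sheet or
on the starting time. It changes sign with $\hat h$, as the orientation does, so
it can be integrated over $\W_{n}$.

By \eqref{eqn: bracket}, $d_{\xi}\ch_{k}$ consists of boundary terms. The faces
$\theta_{1}=0$ and $\theta_{k}=2\pi$ cancel by cyclicity. The faces where
$\theta_{j}$ is a crossing time cancel in pairs, since $\Phi_{C}U=U\Phi_{C'}$ on a
wall. On the face $\theta_{j}=\theta_{j+1}$, two factors combine into the scalar
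$[\,|F|^{2}]_{\theta_{j}}$, and these faces assemble into an integral of this
scalar over the whole circle. Hence
\[
d_{\xi}\ch_{k}=-dE\wedge\ch_{k-2},\qquad E=\int_{0}^{2\pi}|F(\theta)|^{2}d\theta.
\]
Let $f$ be a smooth compactly supported function with $f(0)=1$. Then the finite
sum
\[
\ch=\sum_{j\geq0}f^{(j)}(E)\ch_{2j}
\]
is $d_{\xi}$-closed. It is a compactly supported version of Bismut's Chern
character. We define
\[
\I(u)=\sum_{n\leq n_{0}}\frac1{n!}\int_{\W_{n}\times\{u\}}\Omega\wedge\Theta\wedge\ch.
\]

\subsection{Cancelling the boundary}

\begin{lem}\label{lem: Stokes}
These integrals converge, and $\I(0)=\I(1)$.
\end{lem}

\begin{proof}
We first justify the use of Stokes' theorem. Since $U$ depends only on $u$, we have
$[U]_{\theta}=U+d\theta\wedge du\,\partial_{u}U$, so each term involves at most
one crossing time. We keep this time $\theta_{0}$ and the times
$\theta_{1},\dotsc,\theta_{k}$ as coordinates. Each term is then an integral over a
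subset of $\Wbar_{n}\times[0,1]\times(S^{1})^{k}$, or over the hypersurface in
$\Wbar_{n}\times[0,1]\times(S^{1})^{k+1}$ where $F(\theta_{0})$ lies in a wall.

Cut these sets into finitely many semi-algebraic cells on which the sequence of
chambers is constant. Closed chambers embed in $V/G$, so $\Phi(F(\theta_{j}))$
extends continuously to the closure of a cell. The integrand is therefore the
pull-back of a smooth form by a continuous semi-algebraic map on the closed cell.
Its support is compact, because a bound on $E$ bounds the trigonometric polynomial
$|F|^{2}$, and hence $\Fbar$. Such integrals converge and satisfy Stokes' theorem
\cite{HLTV}.

By the first assertion of Lemma~\ref{lem: boundary}, a face of codimension one of
a cell cannot lie over a subset of $\Wbar_{n}$ of codimension two. The faces over
open subsets are those which appeared in the proof that $\ch$ is closed. So
$\I(1)-\I(0)$ is a sum of integrals over hypersurfaces of $\Wbar_{n}$, multiplied
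by $[0,1]$, and these hypersurfaces are of the three types in
Lemma~\ref{lem: boundary}. On each of them the integrand is given by the same
formula, with the crossing times replaced by their limits. By
\eqref{eqn: bracket}, the factors whose times merge at $\theta$ combine into
$[A]_{\theta}$, where $A$ is the product of their transition matrices.

On a hypersurface of type (1), the matrix $A$ is the same on both sides, because
the connection is flat where $G$ acts freely. So the two sides cancel.

For types (2) and (3) we use Lemma~\ref{lem: sheets}. The $n+1$ possible labels of
the extra branch point turn $1/(n+1)!$ into $1/n!$. The limits of $\Theta$, of $E$,
and of the factors of $\Omega$ from the other branch points are the same on all
the sheets. Let $\theta$ be the time of the crossing, and let $A$ be the merged
matrix on the sheet $k=0$. On the $k$th sheet the loop first turns through a
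further $2\pi k/r$. The rest of the loop is moved by $s^{k}$, and the lift is
$\hat s^{\,k}\hat h$. The net effect in $\Pi\,\sigma(\hat h)$ is to replace $A$ by
$T^{k}A$. For $0<k<r$ there is also the factor $c_{s^{k}}[u]_{\theta}$ from
$\Omega$. Since the boundary orientations agree, the sum over the sheets contains
the factor
\[
\Big[\Big(1+\sum_{k=1}^{r-1}uc_{s^{k}}T^{k}+T^{r}\Big)A\Big]_{\theta},
\]
which vanishes by \eqref{eqn: Hecke}. When $n=n_{0}$, the missing sheets only
contribute terms of degree greater than $n_{0}$.
\end{proof}

\subsection{The two evaluations}
On constant loops in the interior of a chamber, at a fixed value of $u$, we have
\begin{equation}\label{eqn: constant loops}
\ch=\sum_{j}(-1)^{j}f^{(j)}(2\pi|v|^{2})\frac{(2\pi)^{2j}}{(2j)!}
\str\big((d\Phi)^{2j}\sigma(\hat h)\big).
\end{equation}
For $u=0$ this holds for all $v\in V^{h}$. Let $e_{1},\dotsc,e_{2m}$ be a positive
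orthonormal basis of $V$, and put
\[
\kappa=(2\pi^{2})^{m}\str\big(\gamma(e_{1})\dotsb\gamma(e_{2m})\big)\neq0.
\]

\begin{lem}\label{lem: u=0}
$\I(0)=\kappa\,Z_{\rho}(x)$.
\end{lem}

\begin{proof}
At $u=0$ we have $U=1$, and $\Phi=1\otimes\gamma$ is linear. The form $\Omega$
vanishes when a branch point is near the circle. So the integrand is smooth and
compactly supported on $\W_{n}$. We pass to an equivariant resolution of $B_{n}$
and apply the localization formula \cite[\S7.2]{BGV}. The equivariant parameter is
$z=1/2\pi$, since $\int_{\D}[\beta(|p|)]_{\arg p}=2\pi$.

Over the fixed locus of $B_{n}$ all the $p_{i}$ are zero, so
$\Omega=\prod c_{s_{i}}$. There $\V\subset\V_{h}$ has colength $n-\age(h)$, so
$\V_{h}\subset\V(N\cdot0)$. A section $F$ is the sum of a constant in $V^{h}$, its
polar part, and the reflection of its polar part. This splits $\W_{n}$ into the
fixed part $V^{h}$ and the complex bundle $\mathcal N=\V(N\cdot0)/\V_{h}$, whose
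weights are nonzero. By (O3), $V^{h}$ is oriented as in Lemma~\ref{lem: sign}. On
$\P$ we have $R\Gamma(\V(N\cdot0))=V^{h}_{\C}\oplus\mathcal N$, so that
\[
\frac{\mathrm e(\Q_{n})}{\mathrm e(\mathcal N)}
=\frac{t^{\dim V^{h}}}{\mathrm e(R\Gamma(\V))}\bigg|_{t=0}.
\]
Since $\Theta$ represents $\mathrm e(\Q_{n})$, we find that $\I(0)$ is the value of
$\mathbf I(c;\chi)$ at $t=0$ and $z=1/2\pi$, where $\chi(h)=\int_{V^{h}}\ch$.

Let $\dim V^{h}=2j$, and let $v_{1},\dotsc,v_{2j}$ be a positive orthonormal basis
of $V^{h}$. The integral of $(-1)^{j}f^{(j)}(2\pi|v|^{2})$ over $V^{h}$ is
$2^{-j}$. So \eqref{eqn: constant loops} gives
\[
\chi(h)=(2\pi^{2})^{j}\chi_{\rho}(h)
\str\big(\gamma(v_{1})\dotsb\gamma(v_{2j})\,\hat h\big).
\]
Only the top term of $\hat h=\prod R_{P_{i}}(a_{i})$ contributes to the supertrace.
Each plane gives a factor $-\sin\pi a_{i}$, and these signs cancel against the sign
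in Lemma~\ref{lem: sign}. Thus
\[
\chi(h)=\kappa\,(2\pi)^{-2\age(h)}\delta(h)\chi_{\rho}(h).
\]
Proposition~\ref{prop: mirror} and Lemma~\ref{lem: J} now give the result.
\end{proof}

\begin{lem}\label{lem: u=1}
$\I(1)=\kappa\CS(\varphi)$.
\end{lem}

\begin{proof}
By the two previous lemmas $\I(1)$ is independent of $\varepsilon$, and we let
$\varepsilon\to0$. Here $\Omega$ is locally constant. Since
$\dim\W_{n}=4mN+2m$, only the terms $\ch_{k}$ with $k\geq2m$ contribute.

Take the cells from the proof of Lemma~\ref{lem: Stokes}, and adjoin
$q/\varepsilon$ and the matrices $\Phi(F(\theta_{j}))$ as coordinates. We are then
integrating a fixed smooth form over a bounded semi-algebraic family of chains.
Such a family converges to a semi-algebraic chain as $\varepsilon\to0$.

The limit chain lies over $q=0$. There the section $F$ is bounded on the doubled
curve, so it is a constant $v$. Piecewise, the matrices $\Phi(F(\theta_{j}))$ are
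then functions of $v$ alone. The form contains at least $2m$ of their
differentials, so it vanishes on the part of the chain where $v$ lies in a wall.
For $n\geq1$ this is the whole chain, because $v$ has a nontrivial stabilizer by
Lemma~\ref{lem: flattening}(ii).

It remains to consider $\W_{0}=[(V\oplus\Q_{0})/G]$ over the open chambers. There
$\Theta$ integrates to $1$ along $\Q_{0}$, and we obtain
$\I(1)=\frac1{|G|}\int_{V}\ch$. In polar coordinates, with $R=|v|$,
\[
\str(d\Phi)^{2m}=\pm4m\,R^{2m-1}dR\wedge\tr(\varphi^{-1}d\varphi)^{2m-1},
\]
with a sign depending only on $m$. So by \eqref{eqn: constant loops}, $\I(1)$ is a
universal multiple of $\CS(\varphi)$. When $G$ and $\rho$ are trivial,
$\CS(\varphi)=1$ and $\int_{V}\ch=\kappa$. Hence the multiple is $\kappa$.
\end{proof}

Lemmas~\ref{lem: Stokes}, \ref{lem: u=0} and \ref{lem: u=1} prove
Proposition~\ref{prop: main}, since $n_{0}$ was arbitrary. Theorems~\ref{thm: CS}
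and~\ref{thm: volume} follow.\qed

\section{Computing the integrals in dimension four}\label{sec: four}

Let $\dim V=4$. We need a version of the variation formula of Kirk and Klassen
\cite{KK}. Along a singular edge of $S^{3}/G$, the map $\varphi$ intertwines
$T^{+}$ with $T^{-}$. Let $\Lambda_{\eta}$ be the increment along the edge of
$\log\det\varphi$ on the eigenspace with eigenvalue $\eta e^{y_{\eta}}$. We orient
the edge compatibly with $P$.

\begin{lem}\label{lem: variation}
With a universal sign,
\[
dZ_{\rho}=\pm\frac1{4\pi^{2}}\sum_{\mathrm{edges}}\sum_{\eta}\Lambda_{\eta}\,dy_{\eta}.
\]
\end{lem}

\begin{proof}
The denominator of $\CS$ is $\pm24\pi^{2}$. Put $\vartheta=\varphi^{-1}d\varphi$,
and denote a derivative in $x$ by a dot. The derivative of $\tr\vartheta^{3}$ is
$3\,d\tr(\varphi^{-1}\dot\varphi\,\vartheta^{2})$. Across a wall, with
$X^{\pm}=\dot U^{\pm}(U^{\pm})^{-1}$, this 2-form jumps by
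\[
\tr\big((\varphi^{-1}X^{-}\varphi-X^{+})\vartheta^{2}\big)
=d\tr\big(X^{-}d\varphi\,\varphi^{-1}+X^{+}\vartheta\big).
\]
We apply Stokes' theorem twice. Around an edge the $X^{\pm}$ add up to
$\dot T^{\pm}(T^{\pm})^{-1}$, whose diagonal blocks are the scalars
$\dot y_{\eta}$. Along the edge, $\vartheta$ commutes with $T^{+}$ and
$d\varphi\,\varphi^{-1}$ commutes with $T^{-}$. So the edge contributes
$\pm6\sum\Lambda_{\eta}\dot y_{\eta}$, and Theorem~\ref{thm: CS} gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: algebraic}]
The conditions on $U^{\pm}$ and $\varphi$ in Proposition~\ref{prop: main} are
polynomial equations with parameter $c$, and they have a formal solution. By
\cite{Artin2} they have a solution in algebraic power series with the same constant
term. So by Lemma~\ref{lem: variation}, the first derivatives of $Z_{\rho}$ are
linear combinations of logarithms of algebraic functions of $c$. The $c_{s}$ are
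polynomials in the $e^{y_{\eta}}$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: two bridge}]
Let $\rho_{j}$ be induced from the character $h\mapsto\zeta^{j}$. The half spin
representations are $\sigma_{a}$ and $\sigma_{b}$, where $a=(1+q)/2$ and
$b=(1-q)/2$ in $\Z/p$. Also
$\rho_{j}\otimes\sigma_{a}=\sigma_{j+a}\oplus\sigma_{j-a}$, and
$y_{\pm i}=\pm ix/2$. Summed around the knot, $\Lambda_{\eta}$ is a logarithm of
the ratio of the determinants of the longitude on the $\eta$-eigenspaces of
$\sigma^{-}$ and $\sigma^{+}$. So Lemma~\ref{lem: variation} gives
\[
\frac1p\sum_{k\neq0}\delta(h^{k})\zeta^{jk}J_{h^{k}}''=4\pi^{2}Z_{\rho_{j}}''
=\pm\big(l_{j+a}'+l_{j-a}'-l_{j+b}'-l_{j-b}'\big).
\]
Since $\zeta^{ka}+\zeta^{-ka}-\zeta^{kb}-\zeta^{-kb}=\pm\delta(h^{k})$, Fourier
inversion gives $J''_{h^{k}}=\pm\sum_{j}\zeta^{jk}l_{j}'$. Finally, the centralizer
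of $h^{k}$ has order $p$, and $\M(s,s,h^{-k})$ has degree one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: figure eight}]
Take $(p,q)=(5,2)$. Then $V\oplus\R$ is the permutation representation on five
letters, so $\Evee$ is the dual Hodge bundle of the degree five cover. This cover
has even genus $g=n-2$. The knot $K(5,2)$ is the figure-eight. On its irreducible
representations, the eigenvalues $M$ and $L$ of the meridian and longitude satisfy
\cite{CCGLS}
\[
L+L^{-1}=M^{4}-M^{2}-2-M^{-2}+M^{-4}.
\]
With $M^{2}=-e^{ix}$ this says that $\cos l_{j}=\cos2x+\cos x-1$ for $j\neq0$.
Hence
\[
l_{j}'=\pm\frac{1+4\cos x}{\sqrt{(2\cos x-1)(2\cos x+3)}},
\]
while $l_{0}$ is constant. By Proposition~\ref{prop: two bridge} the generating
function is a multiple of this function, and its constant term is $1$.
\end{proof}

\section{The relationship with orbifold Gromov-Witten theory}

Let $\mathcal X=[V_{\C}/G]$. Its orbifold cohomology has a basis $\mathbf 1_{h}$
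indexed by the conjugacy classes of $G$, and the degree two part is spanned by the
rotations. The evaluation maps are proper, so the genus zero theory is defined
without a torus action.

\begin{prop}
At the point $\sum_{(s)}x_{s}\mathbf 1_{s}$, Givental's $J$-function of
$\mathcal X$ is
\[
\sum_{(h)}z^{1-\age(h)}J_{h}(x)\,\mathbf 1_{h},
\]
and the quantum product of two rotations is
\[
\mathbf 1_{s}\star\mathbf 1_{s'}=\sum_{\age(h)=2}
\frac{\partial^{2}J_{h}}{\partial x_{s}\partial x_{s'}}\,\mathbf 1_{h},
\]
the sums being taken over conjugacy classes.
\end{prop}

\begin{proof}
We localize for the scaling action, as in the last section of \cite{BG}. The fixed
locus in the space of stable maps is $\M_{0,n+1}(BG)$, and its virtual normal
bundle is $R\Gamma(\V)$. Pushing forward to the sector of $h$ contributes the
factor $|C_{G}(h)|\,t^{\dim V^{h}}$. The limit $t\to0$ was computed in
Lemma~\ref{lem: J}, and gives the first formula. The second is the coefficient of
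$z^{-1}$ in its second derivative.
\end{proof}

Theorem~\ref{thm: CS} therefore determines the small $J$-function of $\mathcal X$
for every finite $G\subset SO(V)$. When $\dim V\leq5$, all other products of
twisted classes vanish for degree reasons, so it determines the entire small
quantum cohomology ring. When $\dim V=4$, the structure constants of this ring are
algebraic in the $e^{y_{\eta}}$, by Proposition~\ref{prop: algebraic}.

\end{document}
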